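\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sym}{\mathcal{S}}

\title{A short proof of universality for random permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A permutation is \emph{$k$-universal} if all $k!$ patterns of length $k$ occur in it. Alon conjectured that a random permutation typically has this property once its length reaches $(1+\eps)k^2/4$, and He and Kwan used a structure-versus-randomness decomposition to prove that length $2000k^2\log\log k$ is enough. We give a short and elementary proof of their theorem, which in fact works for length $(1+\eps)k^2$.
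\end{abstract}

\section{Introduction}

How large must a combinatorial object be in order to contain a copy of every small object of the same kind? Such questions of \emph{universality} go back at least to Rado~\cite{Rad64}, and random objects are natural candidates for answering them. For graphs the situation is well understood. Alon~\cite{Alo17} determined asymptotically how many vertices are needed to contain all $k$-vertex graphs as induced subgraphs, both for the best possible host and for a random one.

This paper concerns the corresponding problem for permutations. Write $[n]=\{1,\dots,n\}$, and write $\Sym_n$ for the set of permutations of $[n]$. A permutation $\sigma\in\Sym_n$ \emph{contains} the \emph{pattern} $\pi\in\Sym_k$ if some subsequence of $\sigma(1),\dots,\sigma(n)$ is in the same relative order as $\pi(1),\dots,\pi(k)$. It is \emph{$k$-universal} if this holds for all $\pi\in\Sym_k$. The least length of a $k$-universal permutation is at most $(1/2+o(1))k^2$, by a construction of Miller~\cite{Mil09}, and for large $k$ it is at least $1.000076k^2/e^2$, by a theorem of Chroman, Kwan and Singhal~\cite{CKS21}.

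A uniformly random permutation needs length $(1/4+o(1))k^2$ just to contain the increasing pattern, as was shown by Logan and Shepp~\cite{LS77} and by Vershik and Kerov~\cite{VK77}. Alon conjectured that all the other patterns are then present as well (see \cite{Alo16,Arr99}).

\begin{conjecture}\label{conj:alon}
Let $\eps>0$ be fixed and let $n\ge(1+\eps)k^2/4$. Then a uniformly random $\sigma\in\Sym_n$ is $k$-universal w.h.p.\footnote{The abbreviation stands for \emph{with high probability}, that is, with probability tending to $1$ as $k\to\infty$. All logarithms are natural.}
\end{conjecture}

Alon observed that length $O(k^2\log k)$ is sufficient, and asked for a proof that $1000k^2$ is~\cite{Alo16}. He and Kwan~\cite[Theorem~1.2]{HK20} proved that a random permutation of length $2000k^2\log\log k$ is w.h.p.\ $k$-universal. To our knowledge this has remained the best bound; see the recent account of Altschuler, Dubroff and Tikhomirov~\cite{ADT26}. We give a much simpler proof, which also removes the factor $\log\log k$.

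\begin{thm}\label{thm:main}
Let $\eps>0$ be fixed and let $n\ge(1+\eps)k^2$. Then a uniformly random $\sigma\in\Sym_n$ is $k$-universal w.h.p.
\end{thm}

The theorem of He and Kwan is the case $n=2000k^2\log\log k$, and the case $n=1000k^2$ answers Alon's question. Theorem~\ref{thm:main} also contains \cite[Theorem~1.3]{HK20}, which finds almost all patterns at length $20k^2$. The proof uses only basic properties of Poisson processes and the inequalities of Markov and Chebyshev.

\subsection{Discussion and proof outline}

We start from the \emph{multi-threaded scanning} of He and Kwan~\cite{HK20}, a procedure which was also considered by Cibulka and Kyn\v{c}l~\cite{CK17}. View $\sigma$ as a set of points in the plane, divided into horizontal rows. To find $\pi$, choose a shift $t$ and move from left to right, taking the first point in row $\pi(1)+t$, then the next point in row $\pi(2)+t$, and so on. Each shift gives one such \emph{thread}, and we need one thread to finish before it runs out of room.

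He and Kwan take a union bound over all $k!$ patterns. For this they need many threads to behave almost independently, although the threads pass through the same rows. Most of their work goes into controlling the overlaps: they exclude long empty stretches in the rows, split each pattern into a quasirandom part and a structured part, and count the possible structured parts.

We instead take a union bound over \emph{blocks} of about $\log^2k$ consecutive entries of a pattern. Define the \emph{cost} of a block to be the distance needed to scan it from the worst possible starting point. This depends only on the few rows that the block uses, and most pairs of shifts of a block share no row at all, whatever the block looks like. So the average cost of the shifts of a block is concentrated well enough to be bounded for all blocks at once. The rest is deterministic. Given $\pi$, cut it into blocks. Each block is cheap on average over $t$, so for some $t$ the total cost of the blocks is small, and that thread finds $\pi$.

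The passage to blocks and their average costs is the new step. The other tools are standard. The Poisson model of a random permutation goes back to Hammersley~\cite{Ham72}, and for the device of splitting a sum into independent parts by coloring a dependency graph, see Janson~\cite{Jan04}. We set up the scanning procedure in Section~\ref{sec:scanning} and prove Theorem~\ref{thm:main} in Section~\ref{sec:averaging}.

\section{Scanning a Poisson process}\label{sec:scanning}

Consider a Poisson point process of intensity $1$ in the quadrant $(0,\infty)^2$. For a positive integer $y$, \emph{row $y$} is the strip $(0,\infty)\times(y-1,y]$. The horizontal coordinates of the points in a row form a Poisson process of rate $1$, and different rows are independent.

A \emph{word} is a nonempty sequence $w=(w_1,\dots,w_r)$ of \emph{distinct} positive integers, called its letters. We write $w+t=(w_1+t,\dots,w_r+t)$, and we regard $\pi\in\Sym_k$ as the word $(\pi(1),\dots,\pi(k))$. To \emph{scan for $w$ from $x\ge0$}, put $x_0=x$, and for $i=1,\dots,r$ let $x_i$ be the horizontal coordinate of the first point in row $w_i$ strictly to the right of $x_{i-1}$. Let
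\[
F_w(x)=x_r
\]
be the position where the scan ends. The function $F_w$ is nondecreasing, since each step of the scan is, and it depends only on the points in rows $w_1,\dots,w_r$. Note that the points chosen in a scan for $\pi+t$ form a copy of $\pi$.

For fixed $x$, the positions $x_1,\dots,x_{i-1}$ are determined by rows other than $w_i$. Hence the increments $x_i-x_{i-1}$ are independent exponential random variables of mean $1$, and
\begin{equation}\label{eq:mgf}
\E\, e^{\lambda(F_w(x)-x)}=(1-\lambda)^{-r}\qquad\text{for }0<\lambda<1.
\end{equation}

\section{Averaging over threads}\label{sec:averaging}

We now turn to Theorem~\ref{thm:main}. We may assume that $\eps\le1$ and that $k$ is large in terms of $\eps$. Put $\delta=\eps/4$ and
\[
\ell=\lceil\log^2k\rceil,\qquad h=\lceil\delta k\rceil,\qquad m=\lceil(1+2\delta)k\rceil.
\]
These are the length of a block, the number of threads, and the width available to a thread. The \emph{cost} of a word $w$ is
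\[
c(w)=\max_{x\in[m]}\bigl(F_w(x)-x\bigr).
\]
Since $F_w$ is nondecreasing, every real $x$ with $0\le x<m$ satisfies
\begin{equation}\label{eq:step}
F_w(x)\le F_w(\lfloor x\rfloor+1)\le x+1+c(w).
\end{equation}
A \emph{block} is a word with at most $\ell$ letters, all of them in $[k]$. Our only lemma says that every block is cheap on average over its shifts.

\begin{lem}\label{lem:blocks}
W.h.p., every block $w$ satisfies
\[
\sum_{t=1}^{h}c(w+t)\le(1+\delta)\ell h+\ell^4.
\]
\end{lem}

We first show how the theorem follows, and then prove the lemma.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the conclusion of Lemma~\ref{lem:blocks} holds. Take any $\pi\in\Sym_k$ and cut it into $b=\lceil k/\ell\rceil$ consecutive blocks $w^1,\dots,w^b$. By averaging, there is a shift $t\in[h]$ with
\begin{equation}\label{eq:total}
\sum_{j=1}^{b}\bigl(1+c(w^j+t)\bigr)\le b\Bigl(1+(1+\delta)\ell+\frac{\ell^4}{h}\Bigr)=(1+\delta+o(1))k<m.
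\end{equation}
Scan for $\pi+t$ from $0$. By \eqref{eq:step} and induction on $j$, the position reached after $j$ blocks is at most the sum of the first $j$ terms on the left of \eqref{eq:total}, and in particular is less than $m$. So the scan finds a copy of $\pi$ in the rectangle $R=(0,m]\times(0,k+h]$. Thus w.h.p.\ the points in $R$ contain all patterns of length $k$ simultaneously.

It remains to pass to permutations of fixed length. The number $N$ of points in $R$ is Poisson with mean $m(k+h)=(1+3\delta+2\delta^2+o(1))k^2$. As $3\delta+2\delta^2<\eps$, Chebyshev's inequality gives $\Pr(N>n)=o(1)$. Given $N$, the points are independent and uniform in $R$, so their heights, read from left to right, are in uniformly random order. Let $p(s)$ be the probability that a uniformly random permutation of length $s$ is $k$-universal. This is nondecreasing in $s$, because the first $s$ entries of a longer random permutation are in uniformly random order. Therefore
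\[
1-o(1)\le\E\,p(N)\le p(n)+\Pr(N>n)=p(n)+o(1).\qedhere
\]
\end{proof}

\subsection{The average cost of a block}

\begin{proof}[Proof of Lemma~\ref{lem:blocks}]
Fix a block $w$. Bounding a maximum by a sum and applying \eqref{eq:mgf}, we have for every $t\in[h]$ that
\begin{equation}\label{eq:cost}
\E\,e^{\delta c(w+t)}\le m(1-\delta)^{-\ell}\le e^{\delta(1+\delta)\ell}.
\end{equation}
The second inequality holds for large $k$ because $-\log(1-\delta)<\delta+\delta^2$ for $0<\delta\le1/4$, while $\log m=o(\ell)$.

Join two distinct shifts $t,t'\in[h]$ by an edge if $w+t$ and $w+t'$ share a letter. In that case $t'-t=w_i-w_j$ for some $i\ne j$, so this graph has maximum degree less than $\ell^2$. By greedy coloring, we can fix a partition of $[h]$ into at most $\ell^2$ classes, none of which contains an edge. Within a class $T$, the words $w+t$ use pairwise disjoint sets of rows, so their costs are mutually independent. Markov's inequality and \eqref{eq:cost} give
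\begin{equation}\label{eq:tail}
\Pr\Bigl(\sum_{t\in T}c(w+t)>(1+\delta)\ell|T|+\ell^2\Bigr)
\le\frac{\prod_{t\in T}\E\,e^{\delta c(w+t)}}{e^{\delta(1+\delta)\ell|T|+\delta\ell^2}}
\le e^{-\delta\ell^2}.
\end{equation}

There are at most $\ell k^{\ell}$ blocks, each with at most $\ell^2$ classes, and $\ell^3k^{\ell}e^{-\delta\ell^2}=o(1)$ since $\log k=o(\ell)$. So w.h.p.\ the event in \eqref{eq:tail} occurs for no block and no class. Summing over the classes of each block then gives the lemma.
\end{proof}

\section{Concluding remarks}

Theorem~\ref{thm:main} is within a factor of $4$ of Conjecture~\ref{conj:alon}, and its constant is the best that these threads can give. Indeed, for a fixed pattern $\pi$, each $F_{\pi+t}(0)$ is a sum of $k$ independent exponential random variables, so it is less than $(1-\eps)k$ with probability $e^{-\Omega(k)}$. Hence w.h.p.\ each of our threads needs width at least $(1-\eps)k$, as well as $k$ rows.

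For a single pattern there are better strategies. Altschuler, Dubroff and Tikhomirov~\cite{ADT26} determined the optimal online embedding algorithm, and their results imply that any given $\pi\in\Sym_k$ occurs w.h.p.\ in a random permutation of length $0.506k^2$. It would be interesting to know whether averaging over shifts can be combined with such a strategy to lower the constant in Theorem~\ref{thm:main}. Reaching $1/4$ would require more, since to our knowledge Conjecture~\ref{conj:alon} is open even for one pattern at a time (see \cite[Conjecture~5.3]{HK20}).

\end{document}
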